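\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
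\newcommand{\fB}{\mathfrak B}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\Mb}{\overline M}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ft}{ft}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\Spec}{Spec}

\title{Virtual cycles of tropical stable maps in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct balanced virtual fundamental cycles on the spaces of tropical stable maps of any genus to any tropical variety in $\RR^n$ that is locally the fan of a complex hyperplane arrangement. The target need not come from an algebraic variety. If it does, the cycle is the tropicalization of the logarithmic virtual class. The weights are glued from local ones, for which we give a Chern class formula that holds in every genus and depends only on the matroid.
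\end{abstract}

\maketitle

\section{Introduction}

Counts of rational tropical curves in $\RR^n$ are intersection numbers on a balanced moduli fan \cite{GKM09}. If the target is another tropical variety, or if the genus is positive, the space of all tropical stable maps usually has cells of excess dimension. One then needs a virtual fundamental cycle.

Gathmann and Ochse proposed to glue such a cycle from local pieces \cite{GO17}. Their framework concerns genus $0$, and takes the local weights and their compatibility as input. Gathmann, Markwig, and Ochse supplied this input for target curves, where the local weights are Hurwitz numbers, and expected the result to be the tropicalization of an algebraic moduli space \cite{GMO17}. Ranganathan and Usatine constructed virtual weights in genus $0$ for fans of complex hyperplane arrangements \cite{RU21}. In positive genus, weighted moduli spaces have been studied for elliptic curves in the plane \cite{KM09} and for covers of curves \cite{BM13,CMR16}, and notions of balancing appear in \cite{CGM22,CHT24}.

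Here we treat all genera and targets of all dimensions. We call a tropical variety \emph{$\CC$-smooth} if it is locally the Bergman fan of a matroid realizable over $\CC$. This class contains all varieties that are smooth in the sense of \cite{GO17}, and all locally matroidal tropicalizations of varieties over $\CC((t))$. The condition is local, and the local realizations are not required to fit together.

In positive genus it is natural to put weights on the lower-dimensional cells too. To see why, let $X\subset\RR^2$ be the tropical line, and consider genus-$1$ curves with a single, contracted end. Such a map is given by its image point and the length of its loop. The moduli space is thus $X\times\RR_{\ge0}$, whereas the expected dimension is $1$. Our cycle has weight $-\frac1{24}$ on the three rays of $X\times\{0\}$, and weight $-1$ on $\{0\}\times\RR_{\ge0}$. No other ray can balance the last one. Instead, the origin carries the homology class $-[\Mb_{1,1}]$. Its intersection with the boundary of $\Mb_{1,1}$ is $-\frac12$, which is the weight of the last ray divided by the number of automorphisms of a loop.

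Accordingly, the weights of a $d$-dimensional cycle will be homology classes on moduli spaces of stable curves. They are rational numbers on cells of dimension $d$, and zero on larger cells. The balancing condition (definition \ref{def-cycle}) has an equation for every linear function constant on a cell, and it contains the classical one. With this notion we prove the following.

\begin{theorem}\label{thm1}
Let $X\subset\RR^n$ be a $\CC$-smooth tropical variety of dimension $r$. For every genus $g$ and every degree $\Sigma$ with $N\ge1$ ends and $2g-2+N>0$, the space $\cM_g(X,\Sigma)$ of tropical stable maps $h:\Gamma\to X$ carries a canonical balanced cycle $Z_g(X,\Sigma)$ of the expected dimension
\[ \vdim=(r-3)(1-g)+N-K_X\cdot h, \]
with the following properties.
\begin{enumerate}
\item \textup{(Local weights)} If $X$ is the fan of a matroid $M$, its weights are obtained by restricting the class
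\[ \frac1{g!}\,\rho_*\,c_{\mathrm{top}}\big(\cO^{n+1}-R\pi_*S_M\big) \]
of theorem \ref{thm-formula} to boundary strata. Here $S_M$ is the tautological class of $M$.
\item \textup{(Gluing)} Near any curve, $Z_g(X,\Sigma)$ is obtained from the cycles of the local fans of $X$ by pulling back diagonals, as in construction \ref{con-gluing}.
\item \textup{(Correspondence)} If $X$ is the tropicalization of a variety $U$ over $\CC((t))$, then $Z_g(X,\Sigma)$ is the tropicalization of the virtual class of logarithmic stable maps to $U$, in the sense of construction \ref{con-weights}.
\end{enumerate}
\end{theorem}

In particular, counts of curves of any genus through general points of a connected $\CC$-smooth variety do not depend on the points. They agree with the logarithmic Gromov--Witten invariants of every realization (corollary \ref{cor-gw}). For rational covers of a curve we recover the weights of \cite{GMO17}, and (c) confirms their expectation at the level of virtual classes.

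The proof has two main parts. The first is the formula in (a), which shows that the local weights depend only on the matroid. In genus $0$ one can use the Euler class of the sections of a quotient bundle \cite{RU21}, but higher cohomology prevents this in positive genus. We use the tautological \emph{sub}bundle of \cite{BEST23}, twisted so that a nonzero section cannot vanish anywhere. For a matroid with one element, this device is the description of the double ramification cycle as a Brill--Noether class \cite{HKP18,Mol22}.

The second part is a gluing formula for realizable targets in which all terms are tropical cycles. Applied to fans, it supplies the compatibility needed to glue on a non-realizable target. Gluing formulas for the Gromov--Witten invariants of a given degeneration are due to Parker \cite{Par17}, Ranganathan \cite{Ran22}, and Abramovich--Chen--Gross--Siebert \cite{ACGS}, and Maulik and Ranganathan use them to reconstruct invariants from strata \cite{MR25}. We prove the version that we need directly. The idea of cutting edges at auxiliary points comes from \cite{Par17,GO17}.

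Section \ref{sec-prelim} introduces targets, moduli spaces, and cycles. In section \ref{sec-real} we construct the cycle of a realization and prove the Chern class formula. Section \ref{sec-glue} contains the gluing construction and the proof of theorem \ref{thm1}.

\section{Preliminaries}\label{sec-prelim}

All homology and Chow groups have rational coefficients. We write $T=\mathbb G_m^n$, and abbreviate ``piecewise linear with rational slopes'' to PL. A PL function $\varphi$ on a fan defines a ($\mathbb Q$-)line bundle $\cO(\varphi)$ with divisor $\sum_v\varphi(v)D_v$, where $v$ runs over the ray generators.

\subsection{Smooth tropical varieties and their realizations}

Let $M$ be a loopless matroid of rank $r+1$ on $\{0,\dots,n\}$. For $x\in\RR^n$ set $x_0=0$ and
\[ \kappa_M(x)=\max_{B\text{ basis}}\ \sum_{i\in B}x_i. \]
The bases attaining the maximum form a matroid $M_x$. The \emph{Bergman fan} $B(M)$ is the set of all $x$ for which $M_x$ is loopless, with weights $1$. Its star at $x$ is $B(M_x)$. If $L\subset\CC^{n+1}$ realizes $M$, then $B(M)$ is the tropicalization of $\PP(L)\cap T$. We call such varieties, and their images under $GL_n(\ZZ)$, \emph{linear}.

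\begin{definition}[$\CC$-smooth varieties]
A tropical variety $X\subset\RR^n$ is \emph{$\CC$-smooth} if its star $X_x$ at every point $x\in X$ is the tropicalization of a linear variety. A \emph{realization} of $X$ is a subvariety $U$ of the torus over a finite extension of $\CC((t))$ whose tropicalization is $X$, with weights $1$.
\end{definition}

We will replace $t$ by a root whenever convenient, and denote the valuation ring by $R$.

\begin{remark}[Models of a realization]\label{rem-models}
Let $U$ be a realization of $X$, with initial degenerations $U_x$. We use the following facts; see \cite[proposition 4.2]{KP11}, \cite[proposition 7.10]{KS12}, and \cite[section 3]{HK12}.
\begin{enumerate}
\item If $X_x=B(M)$, then $U_x=\PP(L)\cap T$ for a realization $L$ of $M$. For small $\varepsilon>0$ we have $U_{x+\varepsilon u}=(U_x)_u$.
\item Let $\cY$ be the projective toric scheme over $R$ of a polyhedral subdivision $\cD$ of $\RR^n$ that has integral vertices and contains $X$ as a subcomplex. Then the closure $\cU\subset\cY$ of $U$ is smooth over $[\cY/T]$, and it pulls back to the closure under refinements of $\cD$. It meets the component $\cY_x$ of a vertex $x$ in the closure of $U_x$.
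\end{enumerate}
If $X_x+\RR u=X_x$, then $B(M_u)=B(M)$ in (a), so all bases have the same $u$-weight. Hence $U_x$ is then invariant under the subtorus $T_u$ with cocharacter $u$.
\end{remark}

A homogeneous polynomial $\delta$ in conical PL functions acts on fan cycles by taking divisors \cite{AR10}. It also defines a cohomology class $[\delta]$ on every sufficiently fine toric variety.

\begin{lemma}[Diagonals]\label{lem-diag}
Let $U',U''$ be linear varieties with the same tropicalization $F$. Let $\overline Q$ be the closure of $U'\times U''$ in the smooth projective toric variety of a sufficiently fine fan.
\begin{enumerate}
\item The restriction of $[\delta]$ to the closed stratum of $\overline Q$ given by a cone $\sigma$ is determined by the cycle $\delta\cdot(F\times F)$ near $\sigma$.
\item There is a $\delta$ such that $\delta\cdot(F\times F)$ is the diagonal of $F$. If $U'=U''$, then for every such $\delta$ the class $[\delta]$ on $\overline Q$ is that of the closure $\overline\Delta$ of the diagonal.
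\end{enumerate}
\end{lemma}

\begin{proof}
Up to a torus factor, each open stratum of $\overline Q$ is a product of hyperplane arrangement complements, so its $H^k$ is pure of weight $2k$. The exact sequences of the stratification thus show that the homology of a closed stratum is spanned by the closed strata in it. The degrees of $[\delta]$ on these are the weights of $\delta\cdot(F\times F)$. This proves (a).

For $U'=U''$ it follows also that $[\overline\Delta]$ is a polynomial in boundary divisors. Its degrees on the strata are the weights of the tropicalization of the diagonal. Together with (a), this proves (b).
\end{proof}

Explicit functions cutting out diagonals of matroid fans are given in \cite{FR13}.

\subsection{Tropical moduli spaces and their cycles}

\begin{definition}[Tropical stable maps]
A \emph{degree} is a tuple $\Sigma=(u_1,\dots,u_N)$ in $\ZZ^n$ with sum $0$. We always assume that $N\ge1$ and $2g-2+N>0$. A \emph{tropical stable map} $\tau=(\Gamma,h)$ consists of a stable metric graph $\Gamma$ of genus $g$, with vertex genera $g_V$ and $N$ labeled ends, and a continuous map $h:\Gamma\to\RR^n$. We require $h$ to be affine on each edge, with direction $u_\eta\in\ZZ^n$ along a half-edge $\eta$. The directions at each vertex must add up to $0$, and those of the ends must be given by $\Sigma$. An end with direction $0$ is called a \emph{mark}.
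\end{definition}

These maps have finitely many combinatorial types. They form a stack of cones $\cM=\cM_g(\RR^n,\Sigma)$ as in \cite{CCUW20}, and those with image in $X$ form a closed polyhedral subset $\cM_g(X,\Sigma)$. The \emph{germ} $\cM_\tau$ is the cone stack of small deformations of $\tau$, each equipped with its contraction onto the graph of $\tau$.

For a map to $X$ and a point $q\in\Gamma$, choose coordinates with $X_{h(q)}=B(M)$ and add up $\kappa_M(u_\eta)$ over the half-edges at $q$. The sum of these numbers over all $q$ is denoted $K_X\cdot h$. The function $\kappa_M$ represents the log canonical class of a linear realization (see construction \ref{con-taut}). On $X_{h(q)}$ it is therefore intrinsic up to a linear function, and the coordinates do not matter. Moreover, $K_X\cdot h$ is locally constant on $\cM_g(X,\Sigma)$, since the degree of the divisor of a PL function on a graph is the sum of its slopes on the ends.

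Now subdivide $\cM$ into finitely many polyhedra with rational slopes. A cell $\sigma$ has a lattice $\Lambda_\sigma$, given by integral changes of edge lengths and vertex positions. It also has a space $\Mb_\sigma=\prod_V\Mb_{g_V,\val V}$. An inclusion of $\sigma$ as a facet of $\sigma'$ determines a primitive normal vector $u_{\sigma'/\sigma}$ and a gluing map $\xi:\Mb_{\sigma'}\to\Mb_\sigma$.

On the deformations of the curves in $\sigma$ we have the following \emph{coordinates} $\varphi$. To each we attach a class $c(\varphi)\in H^2(\Mb_\sigma)$.
\begin{itemize}
\item The length $\ell_e$ of a bounded edge $e=\{\eta,\eta'\}$ has class $-\psi_\eta-\psi_{\eta'}$.
\item For a boundary divisor $D$ of $\Mb_\sigma$, the total length $\ell_D$ of the new edges of type $D$ has class $[D]$.
\item For a half-edge $\eta$ and a linear form $m$ on $\ZZ^n$, the value $x_{\eta,m}$ of $m\circ h$ at the vertex of $\eta$ has class $m(u_\eta)\,\psi_\eta$.
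\end{itemize}
We extend $c$ to formal linear combinations of coordinates.

\begin{definition}[Cycles]\label{def-cycle}
A \emph{weighting of dimension $d$} assigns to every cell a class $w(\sigma)\in H_{2(d-\dim\sigma)}(\Mb_\sigma)$, compatibly with isomorphisms of cells. For a function $\varphi$ that is constant on $\sigma$ and affine on the adjacent cells, set
\[ \partial_\varphi w(\sigma)=\sum_{\sigma'>\sigma}\frac{d\varphi(u_{\sigma'/\sigma})}{|\Aut(\sigma'/\sigma)|}\;\xi_*w(\sigma'), \]
summed over the isomorphism classes of inclusions of $\sigma$ as a facet. We call $w$ \emph{balanced}, or a \emph{cycle}, if
\[ \partial_\varphi w(\sigma)=c(\varphi)\cap w(\sigma) \]
for all $\sigma$ and all linear combinations $\varphi$ of coordinates that are constant on $\sigma$.
\end{definition}

We identify a cycle with its refinements. In a refinement, a cell inherits the weight of the smallest old cell containing it if the two have the same dimension, and has weight $0$ otherwise. If $\Lambda_\sigma$ is replaced by a sublattice, the weight is divided by the index. The same definitions apply to germs and their products, and we write $Z_\tau$ for the germ of a cycle $Z$ at $\tau$.

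These cycles are a variant of Minkowski weights \cite{FS97}. Related notions exist for toroidal embeddings \cite{Gro18} and, with classes as coefficients, for toric bundles \cite{CMN24}. Whenever $c(\varphi)=0$ we obtain the usual balancing condition. This applies to the positions of marks, and in genus $0$ to the linear functions on the fan $\cM_{0,N}$.

If $\varphi$ is a PL function of the positions of the marks, its \emph{divisor} is defined by the usual formula $(\varphi\cdot w)(\sigma)=\partial_{\varphi-\varphi_\sigma}w(\sigma)$. Here $\varphi_\sigma$ is an affine function of these positions that agrees with $\varphi$ on $\sigma$.

\section{The cycle of a realization and its local weights}\label{sec-real}

\subsection{Tropicalizing the virtual class}

Let $U$ be a realization of $X$, with $\cU\subset\cY$ as in remark \ref{rem-models}. We write $\cA_\cC$ for the Artin fan of a cone stack $\cC$ \cite{CCUW20}.

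\begin{construction}[The algebraic moduli space]\label{con-moduli}
Choose a simplicial subdivision $\cC$ of $\cM\times\RR_{\ge0}$ such that, on each cone, the subdivision of $\Gamma$ along the cells of $\cD$ has constant type. Its slice at height $1$ is a subdivision of $\cM$.

After a base change we can choose ray generators on which all lengths and positions of the subdivided curves are integral, and on which the uniformizer has order $0$ or $1$. We use the lattices spanned by these generators. Set
\[ \fB=(\Mb_{g,N}\times\Spec R)\times_{\cA_{g,N}\times[\mathbb A^1/\mathbb G_m]}\cA_\cC, \]
where $\cA_{g,N}$ is the Artin fan of $\Mb_{g,N}$. This stack is semistable over $R$, of relative dimension $3g-3+N$. The subdivided tropical curves define a semistable curve $\pi:C\to\fB$ and a morphism $C\to[\cY/T]$. Pulling back $\cU\subset\cY$, we obtain
\[ W\subset\cP\longrightarrow C. \]
Here $\cP$ is a $T$-torsor, of degree $0$ on each component of each fiber since $h$ is balanced, and $W$ is smooth and affine over $C$. We denote its relative tangent bundle by $\Theta$.

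Let $\sM\to\fB$ be the space of sections $s$ of $W$, with its relative perfect obstruction theory $(R\pi_*s^*\Theta)^\vee$. A section is the same as a logarithmic map $C\to\cU$ with the given tropicalization. Thus $\sM$ is the space of logarithmic stable maps to $\cU$ with contact orders $\Sigma$, modified by the subdivision and lattices of $\cC$. It is a proper Deligne--Mumford stack over $R$, and its virtual class pushes forward to the usual one \cite{GS13,AW18}.
\end{construction}

\begin{construction}[The weights of a realization]\label{con-weights}
For a cell $\sigma$ of $\cM$, let $\fB_\sigma$ be the corresponding closed stratum of the special fiber of $\fB$. We normalize it and label its branches, so that its points come with an identification of $\sigma$ as a face of their cell. It is smooth over $\CC$ and maps to $\Mb_\sigma$. Let $\sM_\sigma=\sM\times_\fB\fB_\sigma$, with its forgetful map $\ft$ to $\Mb_\sigma$. The \emph{tropicalization of the virtual class} is the weighting $Z(U)=Z_g(U,\Sigma)$ given by
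\[ w(\sigma)=\ft_*[\sM_\sigma]^{\vir}. \]
\end{construction}

We also need a local form of this construction. Let $\tau$ be a vertex of the subdivision, with set of bounded edges $E$, and let $\cC_\tau$ be the induced fan structure on $\cM_\tau$. The stratum of $\cA_{g,N}$ for the graph of $\tau$ is $\cA_\tau\times B\mathbb G_m^E$, where $\cA_\tau$ is the Artin fan of $\Mb_\tau$. Hence
\begin{equation}\label{eq-base}
\fB_\tau=\Mb_\tau\times_{\cA_\tau\times B\mathbb G_m^E}\cA_{\cC_\tau}.
\end{equation}
The two maps to $B\mathbb G_m^E$ are given by the products of the tangent lines at the nodes, and by the linear functions $\ell_e-\ell_e(\tau)$.

More generally, take such vertices $\tau_i$ for several realizations $U_i$, and a simplicial refinement $\mathcal F$ of $\prod\cC_{\tau_i}$ with chosen ray generators. Formula \eqref{eq-base} for the disjoint union of the $\tau_i$ defines a stack $\fB_{\mathcal F}$ over $\prod\fB_{\tau_i}$. We call the pull-back $\sN$ of $\prod\sM_{\tau_i}$ to it a \emph{local model}. For $\beta\in H^{2k}(\sN)$, let $Z(\sN,\beta)$ be the weighting $\sigma\mapsto\ft_*(\beta\cap[\sN_\sigma]^{\vir})$ of $\mathcal F$.

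\begin{proposition}[Properties of $Z(U)$]\label{prop-basic}\leavevmode
\begin{enumerate}
\item $Z(U)$ is a cycle of dimension $\vdim$, supported on $\cM_g(X,\Sigma)$. It does not depend on the subdivisions or on the base change.
\item For a local model, $Z(\sN,\beta)$ is a cycle, and $Z(\sN,1)=\prod Z(U_i)_{\tau_i}$. If $\varphi$ is a function of the positions of the marks that is linear on the cones of $\mathcal F$, then
\[ \varphi\cdot Z(\sN,\beta)=Z\big(\sN,c_1(\cO(\varphi))\,\beta\big). \]
\item If $\tau^+$ is obtained from $\tau$ by attaching a mark in the interior of an edge or end, then $Z(U)_{\tau^+}$ is the pull-back of $Z(U)_\tau$ to $\cM_{\tau^+}\cong\cM_\tau\times\RR$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use throughout that virtual pull-back commutes with proper push-forward and with intersection with divisors \cite{Man12}.

Refining $\cD$ only inserts rational components in $C$, on which $W$ is constant. As $W$ is affine over $C$, this changes neither the sections nor the obstruction theory. So for a finer choice of data we have $\sM'=\sM\times_\fB\fB'$. Let $\sigma'$ be a new cell and $\sigma$ the smallest old cell containing it. Then $\fB'_{\sigma'}\to\fB_\sigma$ is locally a proper toric morphism of orbit closures, of relative dimension $\dim\sigma-\dim\sigma'$. If this number is positive, the push-forward of the fundamental class vanishes. Otherwise the map is generically a gerbe of degree $1/[\Lambda_\sigma:\Lambda_{\sigma'}]$, for the lattices in use. This is the refinement rule, so $Z(U)$ is independent of the choices. The same argument reduces the formula for $Z(\sN,1)$ to the product fan, where it is clear.

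A function $\varphi$ that is constant on $\sigma$ can be made to vanish there by subtracting a multiple of the height, whose line bundle is trivial. Then $\cO(\varphi)$ has a rational section on $\fB_\sigma$, whose divisor is the sum of the images of the $\fB_{\sigma'}$ with coefficients $d\varphi(u_{\sigma'/\sigma})/|\Aut(\sigma'/\sigma)|$. Therefore
\begin{equation}\label{eq-div}
\partial_\varphi w(\sigma)=\ft_*\big(c_1(\cO(\varphi))\cap[\sM_\sigma]^{\vir}\big),
\end{equation}
and likewise for $Z(\sN,\beta)$.

For balancing it remains to check that $c_1(\cO(\varphi))=\ft^*c(\varphi)$ for each coordinate. For $\ell_D$ this holds by definition, and $\cO(\ell_e)$ is the product of the two tangent lines at the node $e$. Over $\sM$ the universal section trivializes $\cP$, and hence the bundle $\cO(m\circ h)$ on the stabilized curve. The restriction of this bundle to the special point $\eta$ is $\cO(x_{\eta,m})$ times the $m(u_\eta)$-th power of the tangent line. So $c_1(\cO(x_{\eta,m}))=m(u_\eta)\psi_\eta$, as required. In particular, affine functions of the positions of marks have trivial bundles, and \eqref{eq-div} gives the last claim of (b).

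The fibers of $W$ are empty over the cells outside $X$, which gives the support. The bundle $\Theta$ is the pull-back of the logarithmic tangent bundle and has degree $-K_X\cdot h$. So the dimension follows from Riemann--Roch.

In (c) we may assume that $\tau$ and $\tau^+$ are vertices. As in the first step, $\sM_{\tau^+}$ and its obstruction theory are pulled back from $\fB_\tau$. We may thus compute the weights with the product of $\cC_\tau$ and the fan of $\PP^1$. By \eqref{eq-base}, the base is then a $\PP^1$-bundle over $\fB_\tau$. Its two boundary sections give the weight $w(\sigma)$ to $\sigma\times\RR_{\ge0}$ and $\sigma\times\RR_{\le0}$. The cell $\sigma\times\{0\}$ gets weight $0$, since its stratum has one-dimensional fibers.
\end{proof}

\subsection{A Chern class formula for the weights of a fan}

Now let $U=\PP(L)\cap T$ be linear with matroid $M$, regarded as a constant realization of $B(M)$. Taking all subdivisions to be fans, we can work over $\CC$, and $Z(U)$ is a fan cycle. We assume for the moment that $N\ge2$ and that the last end is a mark $p$.

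\begin{construction}[The tautological bundle]\label{con-taut}
Let $\hat Y$ be the toric variety, with torus $\hat T$, of the fan cut out in $\RR^{n+1}$ by the hyperplanes $x_i=x_j$ and $x_i=0$. The map $y\mapsto y^{-1}L$ from $\hat T$ to the Grassmannian extends to $\hat Y$. It defines a subbundle
\[ S\subset\cO(-x_0)\oplus\dots\oplus\cO(-x_n) \]
of rank $r+1$ on $[\hat Y/\hat T]$. At the fixed point of a chamber, $S$ is the sum of the $\cO(-x_i)$ over the basis of maximal weight. Its $K$-class $S_M$ therefore depends only on $M$ \cite[section 3]{BEST23}.

The vectors in $S$ with all coordinates nonzero form an irreducible family, smooth over $[\hat Y/\hat T]$ and closed in the $\hat T$-torsor $\hat Y$. So they form the closure of $L\cap\hat T$. Such vectors exist exactly over the preimage of $B(M)\subset\RR^{n+1}/\RR(1,\dots,1)$. There $S\to\cO(-x_0)$ is surjective; let $S'$ be its kernel. Setting $x_0=0$, we see that $W$ is open in an affine bundle under $S'$. Thus $\Theta=S'$, and $\det\Theta=\cO(-\kappa_M)$.
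\end{construction}

Let $a$ be a vector of integers with sum $0$, indexed by the ends. Fix a nondegenerate stability condition $\theta$ of degree $0$, so close to zero that $|\theta(Y)|<\frac12$ for all subcurves $Y$. We need the following result of \cite{HMPPS}. After subdividing the moduli space of tropical curves, there is a quasi-stable model of the universal curve with a PL function $f_a$, with integer slopes and slopes $a$ on the ends, such that $\cO(-f_a)$ is $\theta$-stable. This function is unique up to a constant. If a balanced function with slopes $a$ exists on a curve, it is equal to $f_a$.

\begin{lemma}[Sections do not vanish]\label{lem-sections}
On every fiber, a nonzero section of $\cO(-f_a)$ vanishes nowhere. If there is one, then $f_a$ is balanced.
\end{lemma}

\begin{proof}
Let $Y$ be the union of the components on which the section is not identically zero. Assume that $Y$ meets its complement in $k\ge1$ nodes. The section vanishes at these nodes, so the degree on $Y$ is at least $k$. But stability bounds this degree by $\frac k2+\theta(Y)<k$. Hence $Y$ is the whole curve. As the total degree is $0$, the section has no zeros, and all components have degree $0$.
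\end{proof}

\begin{construction}[The ambient spaces]
A balanced map is determined by $\Gamma$, $\Sigma$, and $h(p)$. So $\cM$ embeds in $\cM_{g,N}^{\mathrm{trop}}\times\RR^n$. Choose a sufficiently fine simplicial subdivision of this product, with ray generators, in which $\cM_g(B(M),\Sigma)$ is a subcomplex. It defines a smooth proper Deligne--Mumford stack
\[ \sP_0\longrightarrow\Mb_{g,N}\times(\PP^1)^n. \]
Let $\sP_0^\circ$ be the open substack given by the subcomplex. It is the $T$-torsor $\cP|_p$ over the corresponding open substack of $\fB$. Evaluation at $p$ gives a morphism $\sM\to\sP_0^\circ$.

Next add $g$ new ends. Let $a_0$ be the vector with entry $-g$ on the first end, $1$ on the new ends, and $0$ elsewhere. For $i=1,\dots,n$, let $a_i$ be the sum of $a_0$ and the $i$-th coordinate of $\Sigma$. Let $h_i=f_{a_i}$, normalized by $h_0(p)=0$ and $h_i(p)=x_i$, where $x$ is the tropical coordinate of $(\PP^1)^n$.

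Choose a smooth modification $\sP$ of $\Mb_{g,N+g}\times(\PP^1)^n$ of the same kind. We take it so fine that it has a forgetful map $\rho:\sP\to\sP_0$, and a semistable curve $\pi:C\to\sP$ on which $(h_0,\dots,h_n)$ defines a morphism to $[\hat Y/\hat T]$. On $C$ we obtain
\[ S\subset\cL_0\oplus\dots\oplus\cL_n,\qquad\cL_i=\cO(-h_i). \]
The $h_i$ need not be balanced, and all subdivisions can be chosen independently of $L$.
\end{construction}

\begin{theorem}[The Chern class formula]\label{thm-formula}
In every genus, the push-forward of $[\sM]^{\vir}$ to the Chow group of $\sP_0$ is
\[ \zeta_M=\frac1{g!}\,\rho_*\,c_k(-R\pi_*S_M),\qquad k=n+1+(r+1)(g-1)+\sum_{j=1}^N\kappa_M(u_j). \]
Hence the weight of a cone $\sigma$ in $Z(U)$ is $\ft_*(\zeta_M\cap[\sP_{0,\sigma}])$, where $\sP_{0,\sigma}$ is the labeled stratum of $\sigma$.
\end{theorem}

\begin{proof}
\textbf{Step 1: A vector bundle with a section.} The monomials of $(\PP^1)^n$ trivialize the bundles $\cL_i|_p=\cO(-x_i)$. Evaluation at $p$ is thus a morphism
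\[ R\pi_*S\longrightarrow\cO^{n+1} \]
on $\sP$. By lemma \ref{lem-sections} it is injective on $H^0$ of every fiber. Represent $R\pi_*S$ by a complex of vector bundles $E^0\to E^1$ on which this morphism is defined. Then $E^0\to E^1\oplus\cO^{n+1}$ is injective on fibers. Its cokernel $\cV$ is a vector bundle of class $\cO^{n+1}-R\pi_*S$, and has rank $k$ by Riemann--Roch.

Let $v$ be the section of $\cV$ induced by $(1,\dots,1)\in\cO^{n+1}$. Its zero locus represents the sections of $S$ with value $(1,\dots,1)$ at $p$. By lemma \ref{lem-sections}, no coordinate of such a section vanishes anywhere. So the zero locus lies in the open substack $\sP^\circ$ where all $h_i$ are balanced and $(h_i-h_0)_{i\ge1}$ maps the tropical curve to $B(M)$.

\textbf{Step 2: The virtual class on $\sP_0^\circ$.} Apply the same construction over $\sP_0^\circ$, to the universal balanced map with $0$-th coordinate $0$. Here $S\to\cO$ is surjective, and the section $1$ of $\cO$ has the required value at $p$. We thus obtain a section $v_\cN$ of the vector bundle
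\[ \cN=\operatorname{Cone}(R\pi_*S'\to\cO^n). \]
Its zeros are the sections of $S$ with $0$-th coordinate $1$ and with the prescribed value at $p$. Their coordinates are nonzero sections of bundles of multidegree $0$, so they are sections of $W$. Hence the zero locus is $\sM$.

As a zero locus, $\sM$ has the deformation complex $[\cO^n\to\cN]\cong R\pi_*S'$ relative to $\fB$. This is the obstruction theory for sections of the affine bundle of construction \ref{con-taut}, and thus the one of construction \ref{con-moduli}. Therefore $[\sM]^{\vir}=v_\cN^![\sP_0^\circ]$.

\textbf{Step 3: Comparison.} Step 1 for $\cL_0$ in place of $S$ gives a bundle $\cV_0$ of rank $g$ on $\sP$, with a section $v_0$. Its zero locus $\mathsf D$ is the locus where $\cL_0$ is trivial. For dimension reasons, $\rho_*v_0^![\sP]$ is a multiple of $[\sP_0]$. Over a smooth curve $C$, the bundle $\cV_0=R^1\pi_*\cL_0(-p)$ is pulled back along the Abel map $C^g\to\operatorname{Jac}C$. By Poincar\'e's formula, its top Chern class on the Jacobian is the class of a point. As the Abel map has degree $g!$, we get
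\[ \rho_*v_0^![\sP]=g!\,[\sP_0]. \]

On $\sP^\circ$, the surjection $S\to\cL_0$ gives an exact sequence of vector bundles $0\to\cV'\to\cV\to\cV_0\to0$, under which $v$ maps to $v_0$. So $v$ restricts to a section $v'$ of $\cV'$ on $\mathsf D\cap\sP^\circ$.

On $\mathsf D$ the function $h_0$ is balanced. The differences $h_i-h_0$ have slope $0$ on the new ends. Hence they are balanced exactly if they are the pull-backs of balanced functions under forgetting these ends. This shows that $\mathsf D\cap\sP^\circ=\mathsf D\cap\rho^{-1}(\sP_0^\circ)$. On this locus, $S$ is the pull-back of the bundle in step 2, tensored with the trivialized bundle $\cL_0$. Contracted rational components do not affect $R\pi_*$, so $(\cV',v')=\rho^*(\cN,v_\cN)$. Consequently
\[ \rho_*v^![\sP]=\rho_*v_\cN^!v_0^![\sP]=v_\cN^!\rho_*v_0^![\sP]=g!\,[\sM]^{\vir}. \]
Since $v^![\sP]$ pushes forward to $c_k(\cV)=c_k(-R\pi_*S_M)$ on $\sP$, the theorem follows.
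\end{proof}

\begin{corollary}[The cycle of a fan]\label{cor-fan}
For all $g$ and $\Sigma$, the cycle $Z_g(U,\Sigma)$ of a linear variety $U$ depends only on its tropicalization $F$. We denote it by $Z(F)$.
\end{corollary}

\begin{proof}
Choose coordinates with $F=B(M)$. By remark \ref{rem-models}, every such $U$ is given in these coordinates by a realization of $M$. By proposition \ref{prop-basic}(c) we may add a mark, and then theorem \ref{thm-formula} applies.
\end{proof}

\section{Gluing the local cycles}\label{sec-glue}

In this section $X$ is any $\CC$-smooth variety, and $\tau=(\Gamma,h)\in\cM_g(X,\Sigma)$. A point $q$ on an edge or end with direction $u$ is called \emph{regular} if $X_{h(q)}+\RR u=X_{h(q)}$. All but finitely many points are regular.

\begin{definition}[Cuttings]
A \emph{cutting} of $\tau$ is a finite set $P$ of regular interior points of edges and ends, together with a \emph{center} $V$ in each component of $\Gamma\setminus P$. Each component must consist of its center and of straight legs of regular points issuing from it. Marks may be attached to the legs at $3$-valent vertices of genus $0$. The cutting is \emph{plain} if there are no such marks, so that all vertices are centers.
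\end{definition}

Plain cuttings exist for all $\tau$. The star of $X$ is constant along a leg. So if we set $F_V=X_{h(V)}$, then $X$ agrees with $h(V)+F_V$ near each point of the component of $V$. In the same way, remark \ref{rem-models} shows that a realization $U$ has the same initial degenerations along this component as the translate $t^{h(V)}U_{h(V)}$.

\begin{construction}[The glued cycle]\label{con-gluing}
Given a cutting, let $\tau^+$ be obtained from $\tau$ by attaching a mark at each $p\in P$. For each center $V$, take its component, attach a mark at each adjacent cut point, and prolong the leg beyond this point to an unbounded \emph{tail}. After translation by $-h(V)$, this is a tropical stable map $\tau_V$ to $F_V$.

Every $p\in P$ gives two marks on these pieces. Their displacements define a map $\ev_p:\prod_V\cM_{\tau_V}\to\RR^n\times\RR^n$. The germ $\cM_{\tau^+}$ is the \emph{matching locus} on which all $\ev_p$ land in the diagonal. Choose polynomials $\delta_p$ cutting out the diagonals of the fans $X_{h(p)}$, and set
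\[ G_P=\prod_{p\in P}\ev_p^*\delta_p\cdot\prod_VZ(F_V)_{\tau_V}. \]
The \emph{gluing property} of a cycle $Z$ says that the pull-back of $Z_\tau$ to $\cM_{\tau^+}$ equals $G_P$.
\end{construction}

\begin{lemma}\label{lem-glued}
$G_P$ is a cycle on $\cM_{\tau^+}$ of dimension $\vdim+|P|$. It does not depend on the choice or the order of the $\delta_p$.
\end{lemma}

\begin{proof}
Choose a linear realization of each $F_V$, and a sufficiently fine local model $\sN$ for the $\tau_V$. The two marks at $p$ evaluate to compactifications of two linear realizations of $X_{h(p)}$, which may be different. This gives a morphism $\ev_p:\sN\to\overline Q_p$ to a variety as in lemma \ref{lem-diag}. By proposition \ref{prop-basic}(b),
\begin{equation}\label{eq-glued}
G_P=Z\Big(\sN,\prod_p\ev_p^*[\delta_p]\Big).
\end{equation}
So $G_P$ is balanced. By lemma \ref{lem-diag}(a), the class $[\delta_p]$ is independent of the choice, and it vanishes on the strata of all cones outside the diagonal. Thus $G_P$ is supported on the matching locus. The coordinates of $\cM_{\tau^+}$ are restrictions of coordinates of the pieces, with the same classes, so $G_P$ is a cycle there.

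Finally, the numbers $1-g_V$ add up to $1-g+|P|$, the pieces have $N+4|P|$ ends in total, and the diagonals have codimension $r|P|$. This gives the dimension.
\end{proof}

\begin{theorem}[Gluing for realizations]\label{thm-gluing}
If $U$ is a realization of $X$, then $Z(U)$ has the gluing property for every cutting.
\end{theorem}

\begin{proof}
By proposition \ref{prop-basic}(c) we have to show that $Z(U)_{\tau^+}=G_P$. Both germs are constant as $\tau^+$ and the centers vary in a suitable relatively open rational polyhedron. So we may assume that these data are rational, and after a base change integral.

We realize $h(V)+F_V$ by $U^V=t^{h(V)}U_{h(V)}$. This is allowed by corollary \ref{cor-fan}. Choose one subdivision $\cD$ that works for $U$ and all $U^V$. We require the images of $\tau^+$ and of the untranslated pieces to lie in its $1$-skeleton, with vertices mapping to vertices.

\textbf{Step 1: The bases and curves.} Choose a sufficiently fine fan $\mathcal F$ on $\prod\cM_{\tau_V}$ in which the matching locus is a subfan $\mathcal F'$. Let $\sN\to\fB_{\mathcal F}$ be the local model for the $U^V$, and $\sN'\to\fB_{\mathcal F'}$ the one for $U$ at $\tau^+$.

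The curve $\tau^+$ and the union of the pieces have the same bounded edges. They also have the same vertices, except that the $3$-valent rational vertices at the cut points are doubled. As $\Mb_{0,3}$ is a point, \eqref{eq-base} identifies $\fB_{\mathcal F'}$ with the open substack of $\fB_{\mathcal F}$ given by the subfan.

Over this substack, each of our semistable curves is a union of subcurves $C_q$, one for each vertex $q$ of the subdivided graph. The curve for $\tau_V$ consists of a part $C^V$, reaching up to and including the $C_p$, and of rational chains for the tails. The curve for $\tau^+$ is obtained from the $C^V$ by identifying the two copies of each $C_p$. The maps to $[\cY/T]$ agree, since they are given by the same PL functions.

\textbf{Step 2: The families $W$.} Over the dense stratum of the base and away from the special points, $C_q$ maps to the open point of $[\cY_{h(q)}/T]$. There $\cP$ is trivialized, and $W$ is the constant family with fiber the initial degeneration at $h(q)$. Since $W$ is smooth over $C_q$, it is the closure of this family. This has two consequences.

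First, $U$ and $U^V$ define the same family $W$ on $C^V$, because their initial degenerations agree along the component of $V$.

Second, let $q$ be a cut point or a point on a tail, with direction $u$. Then $C_q$ has genus $0$, so $\cP|_{C_q}$ is pulled back from the base. The trivialization above has zeros and poles of orders $\pm u$ only. It therefore differs from a fiberwise constant one by a map to $T_u$. The initial degeneration is $T_u$-invariant, so $W|_{C_q}$ is pulled back from the base as well.

As $W$ is affine over the curve, its sections over $C_p$, with or without the tail, are thus just the points of the fiber at the mark. Hence $\sN'$ is the locus in $\sN|_{\fB_{\mathcal F'}}$ where the values at the two marks agree for all $p$.

\textbf{Step 3: The virtual classes.} Both marks at $p$ evaluate to a compactification $\overline U_y$ of the same variety $U_y$, where $y=h(p)$. Choose the fan defining $\overline Q_p$ so that the diagonal of $\RR^n\times\RR^n$ is a subfan. The open part of $\overline Q_p$ given by this subfan is the fiber product of two copies of $\overline U_y$ over the toric quotient stack. The subvariety $\overline\Delta_p$ is its relative diagonal, with normal bundle $\Theta$. The preimage of these open parts is $\sN|_{\fB_{\mathcal F'}}$. So step 2 says that
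\[ \sN'=\sN\times_{\prod\overline Q_p}\prod\overline\Delta_p. \]

On $C_p$ and on the tails, the pull-back of $\Theta$ is trivial along the fibers. The Mayer--Vietoris sequence therefore gives an exact triangle
\[ R\pi_*\Theta\longrightarrow\bigoplus_VR\pi_{V*}\Theta\longrightarrow\bigoplus_p\Theta|_p, \]
where $\pi$ and $\pi_V$ denote the curves for $\tau^+$ and $\tau_V$. Its maps are induced by restriction of sections. So it is a compatibility of obstruction theories, as in the proof of the splitting axiom in \cite{Beh97}. Functoriality of virtual pull-backs \cite{Man12} now shows that each $[\sN'_\sigma]^{\vir}$ is the Gysin pull-back of $[\sN_\sigma]^{\vir}$ along the $\overline\Delta_p$. Pushing forward to $\Mb_\sigma$, we obtain
\[ Z(U)_{\tau^+}=Z\Big(\sN,\prod_p\ev_p^*[\overline\Delta_p]\Big). \]
This is $G_P$ by lemma \ref{lem-diag}(b) and \eqref{eq-glued}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm1}]
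We show that the cycles $G_P$ for plain cuttings are the pull-backs of the germs of a single cycle. Let $P$ be a plain cutting of $\tau$, and regard $G_P$ as a cycle on a small neighborhood of $\tau^+$. Consider a point of this neighborhood, given by a map $\tau'$ to $X$ with marks at a set $P'$. Let $Q$ be disjoint from $P'$, such that $P'\cup Q$ is a plain cutting of $\tau'$ for some choice of centers. We claim that
\begin{equation}\label{eq-claim}
G_{P'\cup Q}\ \text{ is the pull-back of the germ of $G_P$ at $(\tau',P')$.}
\end{equation}

Indeed, cutting $\tau'$ at $P'$ gives deformations $\tau'_V$ of the pieces $\tau_V$. Up to the cut points, the stars of $F_V$ along $\tau'_V$ are those of $X$. From the cut points on, all points of $\tau'_V$ are regular. This holds uniformly along unbounded ends, since a ray has positive distance from every polyhedron disjoint from it. So $Q$ induces a cutting of each $\tau'_V$, with the marks of $P'$ lying on legs. The pieces of these cuttings are exactly the pieces of $\tau'$ for $P'\cup Q$.

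As the fan $F_V$ has a realization, theorem \ref{thm-gluing} applies to this cutting of $\tau'_V$. Take the product of the resulting equations over all $V$, and intersect with the $\ev_p^*\delta_p$ for $p\in P$. The germ of $\delta_p$ at the new position of $p$ cuts out the diagonal of the star there. By lemma \ref{lem-glued}, the result is \eqref{eq-claim}.

We use \eqref{eq-claim} three times. First take $\tau'=\tau$ and $Q=\emptyset$, so that only the cut points move. This does not change the germs $Z(F_V)_{\tau_V}$, by proposition \ref{prop-basic}(c), or by scaling if the piece is a line with just one mark. So $G_P$ equals its own germ at each point of the subspace $\RR^P$ of these motions. It is therefore the pull-back of a fan cycle $\overline G_P$ on $\cM_\tau$. This is balanced, as the coordinates at $\tau$ pull back to sums of coordinates at $\tau^+$ with the same classes.

Next, two plain cuttings of $\tau$ can be made disjoint by such a motion. Their union is then a plain cutting, so \eqref{eq-claim} shows that $\overline G_P$ depends only on $\tau$.

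Finally, \eqref{eq-claim} for general $\tau'$ says that these germs are compatible. They define a locally finite cycle $Z_g(X,\Sigma)$ of dimension $\vdim$. It is supported on $\cM_g(X,\Sigma)$, since $X$ agrees with $h(V)+F_V$ near each component.

To see that finitely many cells suffice, fix a polyhedral structure on $X$. Stratify $\cM_g(X,\Sigma)$ by the combinatorial type of the map and by the cells through which its vertices and edges run. This gives finitely many relatively open polyhedra. Along each of them we can use the same pieces, up to the positions of their marks, so the germ is constant. Hence the cycle is defined on this stratification.

Property (b) holds by construction, for all plain cuttings. Property (c) is theorem \ref{thm-gluing}. In particular $Z_g(F,\Sigma)=Z(F)$ for a fan $F$, so (a) follows from theorem \ref{thm-formula}, after adding a mark if necessary.
\end{proof}

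Assume now that $\Sigma$ has $s$ marks, with evaluation map $\ev$ to $X^s$. On both the tropical and the algebraic side, we keep only the components of a fixed virtual dimension $d$. For $a\in A^j(\Mb_{g,N})$, let $Z(a)$ be the complex with the numerical weights $|\Aut\sigma|^{-1}\int_{w(\sigma)}a$ on the cells $\sigma$ of $Z_g(X,\Sigma)$ of dimension $d-j$.

\begin{corollary}[Gromov--Witten invariants]\label{cor-gw}\leavevmode
\begin{enumerate}
\item $\ev_*Z(a)$ is a tropical cycle in $X^s$ in the usual sense. If $X$ is connected and $d-j=rs$, the weighted number of curves in $Z(a)$ through $s$ general points does not depend on the points.
\item Let $U$ be a realization of $X$, and let $\sM^{\mathrm{gen}}$ be the generic fiber of $\sM$. For all conical PL functions $\varphi_1,\dots,\varphi_{d-j}$ on $(\RR^n)^s$ we have, on sufficiently fine models,
\[ \int_{[\sM^{\mathrm{gen}}]^{\vir}}a\cdot\prod_i\ev^*c_1(\cO(\varphi_i))=\deg\big(\varphi_1\cdots\varphi_{d-j}\cdot\ev_*Z(a)\big). \]
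In particular, the number in (a) is the logarithmic Gromov--Witten invariant of $U$ with the class $a$ and $s$ point conditions.
\end{enumerate}
\end{corollary}

\begin{proof}
Positions of marks have class $0$, so $Z(a)$ is balanced in the usual sense with respect to them. This is all that is needed to push it forward as in \cite[proposition 2.25]{GKM09}. Bergman fans are irreducible \cite{FR13}, so for connected $X$ every cycle of dimension $rs$ in $X^s$ is a multiple of $X^s$. This proves (a).

The integral in (b) can be computed on the special fiber. The special fiber of $\fB$ is the sum of the images of the $\fB_\tau$ over all vertices $\tau$, each divided by $|\Aut\tau|$. So the formula follows from proposition \ref{prop-basic}(b) and the projection formula. For the last statement, take $\varphi_i$ to be ample. The two sides are then the algebraic and the tropical point count, multiplied by the same nonzero degree.
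\end{proof}

\begin{example}[Covers of a curve]
Let $X$ be a smooth curve. Let $V$ be a vertex without contracted edges, mapping with local degree $d_V$ to a vertex of $X$. Its local virtual dimension is the Riemann--Hurwitz number
\[ 2g_V-2+\val V-d_V\,(\val h(V)-2). \]
For a logarithmic stable map, this is a sum of non-negative contributions of the components, and at least one of them is positive if the curve is nodal. So the local moduli space is empty if the number is negative. If it is zero, the space consists of smooth unobstructed covers, and the local weight is the marked Hurwitz number.

Consider a cell in which all vertices are of this last kind, or are $3$-valent, rational, and map to edges of $X$. At each cut point we can take $\delta_p=\max\{x-y,0\}$ for coordinates $x,y$ along the edge. The weight of the cell is then the product of the Hurwitz numbers and the greatest common divisor of the maximal minors of the matching equations. For $g=0$ this is the weight defined in \cite{GMO17}.
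\end{example}

\begin{example}[Constant maps of genus one]
Let $g=1$ and $\Sigma=(0)$, and let $U$ be linear. Then $\sM=\overline U\times\Mb_{1,1}$, with virtual class $c_r(\Theta)-\lambda_1c_{r-1}(\Theta)$. So the ray of loops at the origin has weight $\chi(U)$. A genus-$1$ vertex moving along a ray of direction $u$ has weight $-\frac1{24}\chi(U_u/T_u)$. These Euler characteristics are the weights of the Chern--Schwartz--MacPherson cycles of \cite{LRS20}. For a line in the plane we obtain the example of the introduction.
\end{example}

\begin{remark}[Other matroids]
The class $\zeta_M$ makes sense for every loopless matroid. We have used a complex realization to show that it is supported on maps to $B(M)$, that it glues, and that it depends only on the fan. Whether theorem \ref{thm1} holds in positive genus for targets with non-realizable local matroids is not settled here.
\end{remark}

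\end{document}
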